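\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Global weak solutions of a three-dimensional\\ fluid--plate problem with contact}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an incompressible viscous fluid in a three-dimensional cavity covered by an undamped elastic plate. Weak solutions of this system are known to exist until the plate touches the bottom of the cavity. We prove that they exist on every time interval, whether or not contact occurs. The plate may be clamped or periodic and may touch the bottom initially, and the fluid domain may split and merge in any way. The analysis rests on density results for compactly supported fields, which are obtained from level set cut-offs and Hardy's inequality. We also show that, up to sets of zero area, the contact set does not depend on time, and that enclosed pockets of fluid keep their volume.
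\end{abstract}

\section{Introduction}

Elastic walls that bound a fluid often come into contact. Valves close, vessels collapse, and thin sheets settle on wet substrates. In such an event the fluid domain changes its topology, at a time and place that are part of the unknown solution. This paper concerns the existence of solutions through such events for a standard model, the Navier--Stokes equations in a three-dimensional cavity whose lid is an elastic plate.

Weak solutions of this model were constructed by Chambolle, Desjardins, Esteban and Grandmont \cite{CDEG} for a damped plate and by Grandmont \cite{G08} for an undamped one. These solutions exist as long as the plate does not touch the bottom. The later theories for shells \cite{MC,LR,MS} and for bulk solids \cite{BKS} also stop when the geometry degenerates. For a \emph{two-dimensional} fluid more is known. Grandmont and Hillairet \cite{GH} proved that a damped beam never touches the bottom. Casanova, Grandmont and Hillairet \cite{CGH} used these contact-free strong solutions as approximations and obtained global weak solutions for the undamped beam, with possible contact. This is the result closest to ours. Its starting point, a global strong solution, is not available in three dimensions, where contact has been excluded only for modified models or under additional hypotheses; see \cite{BKLM}. Existence beyond contact is also known for rigid bodies \cite{SST,F03} and for a compressible fluid coupled to a viscoelastic solid \cite{KMT}. To our knowledge, global existence for the three-dimensional incompressible fluid--plate system has remained open.

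We prove global existence for arbitrary data of finite energy (Theorem~\ref{thm:main}). No damping and no repulsive potential is added to the model, and lower order nonlinearities such as that of von K\'arm\'an are allowed. The solution satisfies the energy inequality. It satisfies the usual weak formulation also for test fields that do not vanish near the contact set. In addition we show that a plate which initially touches the bottom in a set of zero area does so at all times (Theorem~\ref{thm:contact}).

The approach comes from the work of Olshanskii and Reusken \cite{OR} on the heat equation in prescribed domains with topological transitions. They do not map the problem to a reference domain. Instead they prove that functions supported away from the boundary are dense in the solution space. To this end they multiply by a cut-off that is a function of a level set function, control its gradient by Hardy's inequality, and use uniform bounds and weak convergence for the remaining terms. At first sight this does not apply to our problem, since a cut-off destroys both incompressibility and the coupling with the plate. However, the horizontal velocity $u'$ determines the vertical velocity and the velocity of the plate, and the only constraint on $u'$ is a homogeneous Dirichlet condition. We therefore apply all cut-offs to $u'$. The resulting density statement holds for every continuous plate, and it yields compactness of the velocities without any lower bound on the gap.

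Several other ingredients are borrowed. Eliminating the vertical velocity is standard for the primitive equations \cite{LTW}. The extension of the velocity above the plate, its vertical contraction and the skew-symmetric form of the convective term go back to \cite{CDEG,G08}. Test fields that are vertical near the structure and vanish near the bottom are used in \cite{CGH}. Our approximation is a penalization in the spirit of \cite{ABF,SST}, and compactness in time is obtained through convergence in measure, as in \cite{RS}.

We do not prove uniqueness, and we do not decide whether contact can develop from a positive initial gap. As in \cite{CGH}, no contact law is imposed beyond non-penetration and the energy inequality.

Section~\ref{s:domain} describes the fluid domains and the cut-offs. The model and its weak formulation are given in Section~\ref{s:model}. Section~\ref{s:prop} contains the density and compactness results. In Section~\ref{s:exist} we construct the solution and study its contact set.

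We write $(\cdot,\cdot)_G$ and $\|\cdot\|_G$ for the inner product and norm of $L^2(G)$. Points are denoted by $(x,z)$, with $x$ horizontal. For vectors we write $u=(u',u_3)$, and $\nabla'$, $\Div'$ act on $x$ only.

\section{Domain evolution}\label{s:domain}

Let $\T$ be a flat two-dimensional torus. The plate lies over a set $\omega$, which is either $\T$ (periodic plate) or a Lipschitz domain in $\T$ (clamped plate). Every bounded Lipschitz domain of $\R^2$ can be regarded in this way. For a number $H>1$, fixed in Section~\ref{s:model}, let
\[
D=\T\times(0,H),\qquad D_\omega=\omega\times(0,H).
\]
Functions in $H^1_0(D_\omega)$ and $H^2_0(\omega)$ are extended by zero. For a continuous function $h\le H-1$ on $\T$ we set
\[
\Omega_h=\{(x,z): 0<z<h(x)\},\qquad S_h=D\setminus\Omega_h .
\]
The fluid occupies $\Omega_h\cap D_\omega$. Negative values of $h$ occur only in the approximate problems.

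The height of the plate will have the regularity
\begin{equation}\label{regh}
h\in L^\infty(0,T;H^2(\T))\cap W^{1,\infty}(0,T;L^2(\T)).
\end{equation}
The embeddings $H^2(\T)\subset W^{1,r}(\T)$, $r<\infty$, are compact, and $W^{1,4}(\T)\subset C^{1/2}(\T)$. Hence bounded sets in \eqref{regh} are relatively compact in $C([0,T];W^{1,4}(\T))$ and in $C([0,T]\times\T)$. We write $\Omega(t)=\Omega_{h(t)}$ and
\[
\cQ=\{(t,x,z): 0<t<T,\ (x,z)\in\Omega(t)\},\quad
\cQ^\circ=\{(t,x,z): 0\le t<T,\ (x,z)\in\Omega(t)\cap D_\omega\}.
\]
The \emph{contact set} is $Z(t)=\{x\in\T: h(t,x)=0\}$. Any closed set is the zero set of a smooth nonnegative function, so no classification of the transitions is possible here.

\subsection{Level set cut-offs}
Fix $\chi\in C^\infty(\R)$ with $0\le\chi\le1$, $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.

\begin{lemma}\label{L:scalar}
Let $h\in C(\T)$, $0\le h\le H-1$, and let $v\in H_0^1(D_\omega)$ vanish a.e.\ in $S_h$. Then $v$ is a limit in $H^1(D)$ of functions from $C_c^\infty(\Omega_h\cap D_\omega)$.
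\end{lemma}
\begin{proof}
Let $\phi(x,z)=\min\{z,\operatorname{dist}(x,\T\setminus\omega)\}$, with $\phi=z$ if $\omega=\T$. Hardy's inequalities on an interval and on the Lipschitz domain $\omega$ (see \cite{OK}) give $v/\phi\in L^2(D_\omega)$. Therefore
\[
\|v\,\nabla\chi(\phi/\eps)\|_D\le C\|v/\phi\|_{\{0<\phi<2\eps\}}\to0\quad\text{for }\eps\to0,
\]
and $v_\eps=\chi(\phi/\eps)v\to v$ in $H^1(D)$. The function $v_\eps$ vanishes outside the compact set $\{\phi\ge\eps,\ z\le h(x)\}$. For $0<\delta<\eps$ the translate $v_\eps(x,z+\delta)$ thus has compact support in $\Omega_h\cap D_\omega$, and it tends to $v_\eps$ in $H^1(D)$ as $\delta\to0$. Mollification completes the proof.
\end{proof}

The second cut-off removes a neighborhood of the contact set. Its level set function is a regularization of $h$.

\begin{lemma}\label{L:theta}
Let $h\ge0$ satisfy \eqref{regh}. For $0<\eps<1$ there is $\theta_\eps:[0,T]\times\T\to[0,1]$ such that $\theta_\eps=0$ where $h\le\eps/2$, $\theta_\eps=1$ where $h\ge5\eps/2$, and, for a.e.\ $t$,
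\begin{equation}\label{theta}
\begin{gathered}
\|\nabla\theta_\eps\|_{L^9(\T)}+\|\partial_t\theta_\eps\|_\T\le C\eps^{-1},\qquad
\|\nabla^2\theta_\eps\|_\T\le C\eps^{-2},\\
\|\nabla^2\theta_\eps\|_{L^9(\T)}+\|\nabla^3\theta_\eps\|_\T+\|\partial_t\nabla\theta_\eps\|_\T\le C\eps^{-3},
\end{gathered}
\end{equation}
with $C$ independent of $t$ and $\eps$.
\end{lemma}
\begin{proof}
Let $\tilde h$ be the mollification of $h$ in $x$ with radius $c\eps^2$. Since $h(t)$ is bounded in $C^{1/2}(\T)$, we have $|\tilde h-h|\le\eps/2$ for small $c$, and $|\nabla\tilde h|\le C\eps^{-1}$. By \eqref{regh},
\[
\|\nabla\tilde h\|_{L^{18}}+\|\nabla^2\tilde h\|_\T+\|\partial_t\tilde h\|_\T\le C,\qquad
\|\nabla^2\tilde h\|_{L^9}+\|\nabla^3\tilde h\|_\T+\|\partial_t\nabla\tilde h\|_\T\le C\eps^{-2}.
\]
Set $\theta_\eps=\chi(\tilde h/\eps)$ and apply the chain rule. The products $\nabla^2\tilde h\,\nabla\tilde h$ and $\partial_t\tilde h\,\nabla\tilde h$ are estimated with the pointwise bound for $\nabla\tilde h$.
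\end{proof}

We also need an inequality of Lions and Villani \cite{LV}.

\begin{lemma}\label{L:LV}
For $0\le h\in H^2(\T)$ and $\eps>0$ one has
$I:=\int_\T|\nabla h|^4(h+\eps)^{-2}\,dx\le C\|\nabla^2h\|_\T^2$, with $C$ independent of $\eps$.
\end{lemma}
\begin{proof}
Integration by parts gives $I=\int_\T\Div(|\nabla h|^2\nabla h)(h+\eps)^{-1}dx\le CI^{1/2}\|\nabla^2h\|_\T$.
\end{proof}

\section{Model problem and function spaces}\label{s:model}

Let $\nu>0$, $\bD u=\frac12(\nabla u+\nabla u^T)$ and $\sigma=2\nu\bD u-pI$. The elastic energy of the plate is
\[
\cE(h)=\tfrac12\|\Delta h\|_\T^2+\Pi(h),\qquad \Pi\in C^1(W^{1,4}(\T)),\quad\Pi\ge0 .
\]
The Kirchhoff plate corresponds to $\Pi=0$. Other examples are the tension $\Pi(h)=\beta\|\nabla h\|_\T^2$ with $\beta>0$, and the von K\'arm\'an energy, which is the squared $L^2$ distance of $\frac12\nabla h\otimes\nabla h$ from the space of symmetric gradients. With unit densities, the system reads
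\begin{equation}\label{model}
\begin{aligned}
\partial_tu+(u\cdot\nabla)u-\Div\sigma&=f,\quad\Div u=0&&\text{in }\Omega(t)\cap D_\omega,\\
\partial_t^2h+\Delta^2h+\Pi'(h)&=g-e_3\cdot\sigma|_{z=h}(-\nabla h,1)^T&&\text{in }\omega\setminus Z(t),\\
u|_{z=h}&=\partial_th\,e_3,\quad h\ge0&&\text{in }\omega .
\end{aligned}
\end{equation}
The velocity vanishes on the bottom and on the lateral wall, and the plate is clamped in the sense that $h(t)-h_0\in H_0^2(\omega)$. The initial values of $(u,h,\partial_th)$ are $(u_0,h_0,h_1)$. We assume
\begin{equation}\label{data}
\begin{gathered}
0\le h_0\in H^2(\T),\qquad h_1\in L^2(\T),\qquad u_0\in L^2(\Omega_{h_0})^3,\\
f\in L^2((0,T)\times\T\times\R_+)^3,\qquad g\in L^2((0,T)\times\T).
\end{gathered}
\end{equation}
Put
\[
E_0=\tfrac12\|u_0\|_{\Omega_{h_0}}^2+\tfrac12\|h_1\|_\T^2+\cE(h_0),\qquad
M_0=\sqrt{2E_0}+\int_0^T\big(\|f\|_{\T\times\R_+}^2+\|g\|_\T^2\big)^{1/2}dt .
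\]
We fix $H$ so large that $|\eta|\le H-1$ for all $\eta\in H^2(\T)$ with $\int_\T\eta=\int_\T h_0$ and $\|\Delta\eta\|_\T\le M_0$.

\subsection{Function spaces}
For $v\in H_0^1(D_\omega)^2$ define the divergence-free field
\[
\cL v=\Big(v,\ -\int_0^z\Div'v(x,s)\,ds\Big).
\]
The field $U=\cL v$ is absolutely continuous on a.e.\ vertical line. It vanishes at $z=0$, and at $z=H$ it equals $(\gamma U)e_3$, where
\[
\gamma U:=U_3(\cdot,H)=-\Div'\int_0^Hv\,dz .
\]
In particular $\int_\T\gamma U=0$, and
\begin{equation}\label{lift}
\|U\|_D+\|\partial_zU\|_D+\|\gamma U\|_\T\le C\|v\|_{H^1(D)} .
\end{equation}
For continuous $h$ with $0\le h\le H-1$, the velocity space is
\[
V(h)=\{U=\cL v:\ v\in H_0^1(D_\omega)^2,\ v=0\text{ a.e.\ in }S_h,\ \nabla U\in L^2(\Omega_h)\}.
\]
A field $U\in V(h)$ belongs to $H^1(\Omega_h)^3$, vanishes on the bottom and for $x\notin\omega$, and equals $(\gamma U)e_3$ on and above the plate. Thus $V(h)$ encodes all kinematic conditions, and $\gamma U$ is the velocity of the plate. The kinetic energy is described by the form
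\[
m_h(U,W)=(U,W)_{\Omega_h}+(\gamma U,\gamma W)_\T .
\]

We call $(u,h)$ \emph{admissible} if the following two conditions hold:
\begin{itemize}
\item $h$ satisfies \eqref{regh}, $0\le h\le H-1$, $h(0)=h_0$ and $h(t)-h_0\in H_0^2(\omega)$;
\item $u\in L^\infty(0,T;L^2(D)^3)$, $\nabla u\in L^2(\cQ)$, and for a.e.\ $t$ we have $u(t)\in V(h(t))$ and $\gamma u(t)=\partial_th(t)$.
\end{itemize}
A \emph{test pair} for $h$ consists of $w\in C^1([0,T]\times\overline D)^3$ and $\zeta\in L^\infty(0,T;H^2(\T))$ such that:
\begin{itemize}
\item $\Div w=0$ in $\cQ$, $w|_{z=0}=0$ and $w|_{z=h}=\zeta e_3$;
\item $w=0$ for $(t,x)$ outside a compact subset of $[0,T)\times\omega$;
\item $w$ is of class $C^2$ in a neighborhood of $\{(t,x,0):h(t,x)=0\}$.
\end{itemize}
The last condition is void if there is no contact. Multiplying \eqref{model} by a test pair and integrating by parts leads to the residual
\begin{align*}
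\cR(w,\zeta)={}&\int_0^T\Big[-(u,\partial_tw+(u\cdot\nabla)w)_{\Omega(t)}+2\nu(\bD u,\bD w)_{\Omega(t)}-(f,w)_{\Omega(t)}\Big]dt\\
&+\int_0^T\Big[-(\partial_th,\partial_t\zeta)_\T+\langle\cE'(h),\zeta\rangle-(g,\zeta)_\T\Big]dt
-(u_0,w(0))_{\Omega_{h_0}}-(h_1,\zeta(0))_\T .
\end{align*}

\begin{definition}\label{def}
An admissible pair $(u,h)$ is a \emph{weak solution} if $\cR(w,\zeta)=0$ for all test pairs and, for a.e.\ $t\in(0,T)$,
\begin{equation}\label{energy}
\tfrac12m_{h(t)}(u,u)+\cE(h(t))+2\nu\int_0^t\|\bD u\|_{\Omega(s)}^2ds
\le E_0+\int_0^t\big[(f,u)_{\Omega(s)}+(g,\partial_th)_\T\big]ds .
\end{equation}
\end{definition}

\section{Properties of the velocity and test spaces}\label{s:prop}

The results of this section are obtained in four steps.
\begin{itemize}
\item[a)] (Lemma~\ref{L:dense}) Fields with compactly supported horizontal part separate the elements of $V(h)$. The usual integration by parts formulas remain valid at contact.
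\item[b)] (Lemma~\ref{L:shift}) Horizontal translations of the velocity are estimated independently of the size of the gap.
\item[c)] (Lemma~\ref{L:compact}) Sequences with bounded penalized dissipation are compact in $L^2$.
\item[d)] (Lemma~\ref{L:test}) It suffices to verify the weak formulation for the fields in a).
\end{itemize}

\begin{lemma}\label{L:dense}
Let $h\in C(\T)$, $0\le h\le H-1$, and $U\in V(h)$.
\begin{itemize}
\item[\rm(i)] There are $\varphi_n\in C_c^\infty(\Omega_h\cap D_\omega)^2$ with $\cL\varphi_n\to U$ in $L^2(D)$ and $\gamma\cL\varphi_n\to\gamma U$ in $L^2(\T)$. In particular, if $m_h(U,\cL\varphi)=0$ for all such $\varphi$, then $U=0$.
\item[\rm(ii)] $2(\bD U,\bD W)_{\Omega_h}=(\nabla U,\nabla W)_{\Omega_h}$ for all $W\in V(h)$.
\item[\rm(iii)] $\int_{\Omega_h}U\cdot\nabla(U\cdot W)=\int_\T(\gamma U)^2\,\gamma W$ for all $W\in V(h)\cap C^1(\overline D)^3$.
\end{itemize}
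\end{lemma}
\begin{proof}
The approximation in (i) follows from Lemma~\ref{L:scalar}, applied to $U'$, and \eqref{lift}. If $m_h(U,\cL\varphi_n)=0$ for all $n$, then $m_h(U,U)=0$. Hence $U'=0$ and $U=\cL U'=0$.

By Lemma~\ref{L:scalar}, $U'$ and $W'$ belong to $H_0^1(\Omega_h)^2$. For $(i,j)\ne(3,3)$, at least one of $U_j$, $W_i$ is therefore in $H_0^1(\Omega_h)$, and so
$(\partial_iU_j,\partial_jW_i)_{\Omega_h}=(\partial_jU_j,\partial_iW_i)_{\Omega_h}$. For $i=j=3$ this identity is trivial. The sum over $i,j$ equals $(\Div U,\Div W)_{\Omega_h}=0$, which gives (ii).

For (iii) let $F=U\cdot W\in H^1(\Omega_h)$. Then
$(U',\nabla'F)_{\Omega_h}=-(\Div'U',F)_{\Omega_h}=(\partial_zU_3,F)_{\Omega_h}$. Thus the left-hand side of (iii) equals $\int_{\Omega_h}\partial_z(U_3F)$, and we integrate along vertical lines.
\end{proof}

For $y\in\R^2$ we write $\delta_yU(x,z)=U(x+y,z)-U(x,z)$.

\begin{lemma}\label{L:shift}
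Let $h\le H-1$ and $\|h\|_{C^{1/2}(\T)}\le K$. Let $U=\cL v$ with $v\in H_0^1(D_\omega)^2$ and $\nabla U\in L^2(\Omega_h)$. Then, for $|y|\le1$,
\begin{equation}\label{shift}
\|\delta_yU\|_D+\|\delta_y\gamma U\|_\T\le C\big(|y|^{1/4}\|\nabla U\|_{\Omega_h}+\|\partial_zU\|_{S_h}\big),
\end{equation}
with $C=C(K,H)$. If $h\ge0$ and $U\in V(h)$, then
\begin{equation}\label{L94}
\|U\|_{L^{9/4}(D)}\le C\|\nabla U\|_{\Omega_h}.
\end{equation}
\end{lemma}
\begin{proof}
Extend $U$ by zero to $z<0$. The extension is in $H^1$ on the open set $\{z<h\}$. Let $\ell=(K+1)|y|^{1/2}$. If $z<h(x)-\ell$, the segment from $(x,z)$ to $(x+y,z)$ lies in $\{z<h\}$. Hence
\begin{equation}\label{low}
\|\delta_yU\|_{\{z<h-\ell\}}\le|y|\,\|\nabla U\|_{\Omega_h}.
\end{equation}
Now let $h(x)-\ell\le z\le H$ and $h(x)-2\ell<s<h(x)-\ell$. Since $s>h(x+y)-3\ell$, we have
\[
|\delta_yU(x,z)|\le|\delta_yU(x,s)|+P(x)+P(x+y),\qquad P(x):=\int_{h(x)-3\ell}^H|\partial_zU(x,r)|\,dr .
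\]
Here $\|P\|_\T\le(3\ell)^{1/2}\|\partial_zU\|_{\Omega_h}+H^{1/2}\|\partial_zU\|_{S_h}$. We average over $s$ and use \eqref{low}. This bounds the $L^2(\T)$ norm of $\sup_{h-\ell\le z\le H}|\delta_yU(\cdot,z)|$ by
\[
C(|y|\ell^{-1/2}+\ell^{1/2})\|\nabla U\|_{\Omega_h}+C\|\partial_zU\|_{S_h}.
\]
Together with \eqref{low} this proves \eqref{shift}.

If $U\in V(h)$, then $\partial_zU=0$ in $S_h$, and $\|U\|_D+\|\partial_zU\|_D\le C\|\nabla U\|_{\Omega_h}$. By \eqref{shift}, the norm of $U$ in $H^{1/5}(D)$ is bounded by $C\|\nabla U\|_{\Omega_h}$. Since $H^{1/5}(D)\subset L^{30/13}(D)\subset L^{9/4}(D)$, we obtain \eqref{L94}.
\end{proof}

In the approximate problems the condition $U'=0$ in $S_h$ is penalized. For $N\in\mathbb N$ let
\[
a_h^N(U,W)=\nu(\nabla U,\nabla W)_{\Omega_h}+N(U',W')_{S_h}+N(\nabla U',\nabla W')_{S_h}.
\]
For $U=\cL U'$ we have $\partial_zU_3=-\Div'U'$, and therefore
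\begin{equation}\label{pen}
\|U'\|_{H^1(D)}^2+N\|U'\|_{S_h}^2+N\|\partial_zU\|_{S_h}^2\le C\,a_h^N(U,U).
\end{equation}

\begin{lemma}\label{L:compact}
Let $N_j\to\infty$. Let $h_j\le H-1$ be bounded in $C^{1/2}(\T)$ and converge uniformly to $h\ge0$. Let $U_j\in\cL(C_c^\infty(D_\omega)^2)$ with $\sup_ja_{h_j}^{N_j}(U_j,U_j)<\infty$. Then there is $U\in V(h)$ such that, for a subsequence, $U_j\to U$ in $L^2(D)$ and $\gamma U_j\to\gamma U$ in $L^2(\T)$.
\end{lemma}
\begin{proof}
By \eqref{pen}, a subsequence of $U_j'$ converges weakly in $H_0^1(D_\omega)^2$ to some $v$ that vanishes on $\{z>h\}$. By \eqref{lift}, $U_j\rightharpoonup U:=\cL v$ and $\gamma U_j\rightharpoonup\gamma U$ in $L^2$. Every compact subset of $\Omega_h$ lies in $\Omega_{h_j}$ for large $j$. Hence $\nabla U\in L^2(\Omega_h)$ and $U\in V(h)$.

The derivatives $\partial_zU_j$ are bounded in $L^2(D)$. By \eqref{shift} and \eqref{pen},
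\[
\|\delta_yU_j\|_D+\|\delta_y\gamma U_j\|_\T\le C(|y|^{1/4}+N_j^{-1/2}).
\]
For each fixed $j$ the left-hand side tends to zero with $y$. So it does so uniformly in $j$, and the Kolmogorov--Riesz theorem gives strong convergence.
\end{proof}

\begin{lemma}\label{L:test}
Let $(u,h)$ be admissible. If $\cR(\cL\varphi,\gamma\cL\varphi)=0$ for all $\varphi\in C_c^\infty(\cQ^\circ)^2$, then $\cR(w,\zeta)=0$ for all test pairs.
\end{lemma}
\begin{proof}
For fields $W$ on $(0,T)\times D$ put $\gamma W=W_3|_{z=H}$, $\cR(W)=\cR(W,\gamma W)$ and
\[
\tn W=\operatorname*{ess\,sup}_{0<t<T}\big(\|W\|_{W^{1,9}(D)}+\|\partial_tW\|_D+\|\gamma W\|_{H^2(\T)}+\|\partial_t\gamma W\|_\T\big).
\]
By \eqref{L94}, $u\otimes u\in L^1(0,T;L^{9/8}(D))$. So every term of $\cR$ is weak-$*$ continuous on $\tn\cdot$-bounded sets. For the initial terms this follows from weak convergence in $H^1(0,T;L^2)$. Consequently,
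\begin{equation}\label{weakcont}
\sup_n\tn{W_n}<\infty\ \text{ and }\ W_n\to W\text{ in }L^1((0,T)\times D)
\quad\Longrightarrow\quad\cR(W_n)\to\cR(W).
\end{equation}

\textbf{Fields vanishing near the contact set.}
Let $\tn W<\infty$, $\Div W=0$, $W|_{z=0}=0$ and $W=(\gamma W)e_3$ for $z\ge h$. Assume that $W=0$ for $(t,x)$ outside a compact set $K\subset[0,T)\times\omega$ on which $h\ge h_*>0$. Extend $W$ by zero to $z<0$, by $(\gamma W)e_3$ to $z>H$, and evenly to $t<0$. For $1<\lambda<2$ define
\[
W^\lambda(t,x,z)=(\lambda W',W_3)\big(t,x,\lambda z-\tfrac12(\lambda-1)h_*\big).
\]
This field is divergence free and $\gamma W^\lambda=\gamma W$. For $t\ge0$ its horizontal part is supported in
\[
\big\{(t,x)\in K,\ \ \tfrac{\lambda-1}{2\lambda}h_*\le z\le h-\tfrac{\lambda-1}{2\lambda}h_*\big\},
\]
a compact subset of $\cQ^\circ$. A sufficiently fine mollification of $W^\lambda$ in $(t,x,z)$ therefore has the form $\cL\varphi$ with $\varphi\in C_c^\infty(\cQ^\circ)^2$. The contraction and the mollification are uniformly bounded in $\tn\cdot$. Letting first the radius of mollification tend to zero and then $\lambda\to1$, we obtain $\cR(W)=0$ from \eqref{weakcont}.

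\textbf{General test pairs.}
Let $(w,\zeta)$ be a test pair and $W(t,x,z)=w(t,x,\min\{z,h\})$. Then $W=w$ in $\cQ$ and $W=\zeta e_3$ for $z\ge h$. Hence $\Div W=0$ and $\cR(W)=\cR(w,\zeta)$, and the chain rule gives $\tn W<\infty$. Let $\Psi=\int_0^zW'\,ds$ and $\Phi=\Psi|_{z=H}=\int_0^hw'\,dz$. With $\theta_\eps$ from Lemma~\ref{L:theta} we set
\[
W^\eps=\cL(\theta_\eps W')=\theta_\eps W-(\nabla\theta_\eps\cdot\Psi)e_3,\qquad
\gamma W^\eps=\theta_\eps\zeta-\nabla\theta_\eps\cdot\Phi .
\]

Choose $\eps_0>0$ such that $w$ is $C^2$ near the compact set $\{0\le z\le h\le\eps_0\}$. On this set $|\nabla_{t,x}w|\le Cz$, because $w|_{z=0}=0$. Consequently $|\partial_zw_3|=|\Div'w'|\le Ch$ for $0<z<h$. Since $w'$ vanishes at $z=0$ and at $z=h$, Rolle's theorem gives $|\partial_zw'|\le Ch$ there. Thus $|w|\le Ch^2$. Moreover,
\[
\nabla_{t,x}\Psi=\int_0^{\min\{z,h\}}\nabla_{t,x}w'\,ds,\qquad
\nabla^2\Phi=\int_0^h\nabla'^2w'\,dz+\nabla'w'|_{z=h}\otimes\nabla h .
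\]
For $3\eps<\eps_0$ it follows that, where $h\le3\eps$,
\begin{equation}\label{vanish}
\begin{gathered}
|\Psi|+|\Phi|\le C\eps^3,\qquad
|W|+|\zeta|+|\nabla_{t,x,z}\Psi|+|\nabla_{t,x}\Phi|\le C\eps^2,\\
|\nabla\zeta|+|\nabla^2\Phi|\le C\eps(1+|\nabla h|).
\end{gathered}
\end{equation}
All derivatives of $\theta_\eps$ are supported in $\{h\le3\eps\}$. Combining \eqref{vanish} with \eqref{theta}, we get for a.e.\ $t$
\begin{align*}
\|\nabla^2\gamma W^\eps\|_\T&\le\|\nabla^2\zeta\|_\T+C\eps\|\nabla\theta_\eps\|_{L^4}\|1+|\nabla h|\|_{L^4}+C\eps^2\|\nabla^2\theta_\eps\|_\T+C\eps^3\|\nabla^3\theta_\eps\|_\T\le C,\\
\|\nabla W^\eps\|_{L^9}&\le\|\nabla W\|_{L^9}+C\eps^2\|\nabla\theta_\eps\|_{L^9}+C\eps^3\|\nabla^2\theta_\eps\|_{L^9}\le C,\\
\|\partial_tW^\eps\|_D&\le\|\partial_tW\|_D+C\eps^2(\|\partial_t\theta_\eps\|_\T+\|\nabla\theta_\eps\|_\T)+C\eps^3\|\partial_t\nabla\theta_\eps\|_\T\le C .
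\end{align*}
The last estimate also holds for $\partial_t\gamma W^\eps$, with $\partial_t\zeta$ in place of $\partial_tW$. Finally, $\|W^\eps-W\|_{L^9}+\|\gamma W^\eps-\zeta\|_\T\le C\eps^2$. Hence $\tn{W^\eps}\le C$ and $W^\eps\to W$. The first part of the proof gives $\cR(W^\eps)=0$, and \eqref{weakcont} yields $\cR(W)=0$.
\end{proof}

\section{Global existence}\label{s:exist}

We collect the hypotheses used in this section.

\begin{assumption}\label{ass}
The set $\omega$ is the torus $\T$ or a Lipschitz domain in $\T$. Furthermore $\nu>0$, $0<T<\infty$, $0\le\Pi\in C^1(W^{1,4}(\T))$, and the data satisfy \eqref{data}.
\end{assumption}

For each finite union $K\subset D_\omega$ of closed balls with rational centers and radii, choose a countable dense subset of $\{\varphi\in C^\infty(\overline D)^2:\supp\varphi\subset K\}$. Enumerate all these functions as $\varphi^1,\varphi^2,\dots$. Then every $\varphi\in C_c^\infty(D_\omega)^2$ is a $C^\infty$ limit of functions $\varphi^k$ supported in a prescribed neighborhood of $\supp\varphi$. Put $W^k=\cL\varphi^k$ and $X_N=\operatorname{span}\{W^1,\dots,W^N\}$. Elements of $X_N$ vanish near $z=0$ and are extended by zero to $z<0$. For $U,W\in X_N$ let
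\begin{align*}
m_h^N(U,W)&=m_h(U,W)+N^{-1}(U,W)_D,\\
b_h(U,W)&=\tfrac12((U\cdot\nabla)U,W)_{\Omega_h}-\tfrac12((U\cdot\nabla)W,U)_{\Omega_h}-\tfrac12\int_\T\gamma U\,(U\cdot W)|_{z=h}\,dx .
\end{align*}
The approximate problem is to find $U_N:[0,T]\to X_N$ and $h_N(t)=h_0+\int_0^t\gamma U_N\,ds$ such that, for all $W\in X_N$,
\begin{equation}\label{galerkin}
\begin{gathered}
\frac d{dt}m_{h_N}^N(U_N,W)+b_{h_N}(U_N,W)+a_{h_N}^N(U_N,W)+\langle\cE'(h_N),\gamma W\rangle
=(f,W)_{\Omega_{h_N}}+(g,\gamma W)_\T,\\
m_{h_0}^N(U_N(0),W)=(u_0,W)_{\Omega_{h_0}}+(h_1,\gamma W)_\T .
\end{gathered}
\end{equation}
No sign condition is imposed on $h_N$. We abbreviate $\Omega_N=\Omega_{h_N(t)}$, $S_N=S_{h_N(t)}$ and
\[
A_N(t)=a_{h_N}^N(U_N,U_N),\qquad E_N(t)=\tfrac12m_{h_N}^N(U_N,U_N)+\cE(h_N).
\]

\begin{lemma}\label{L:galerkin}
Problem \eqref{galerkin} has an absolutely continuous solution on $[0,T]$, with $|h_N|\le H-1$ and
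\begin{equation}\label{energyN}
E_N(t)+\int_0^tA_N\,ds\le E_0+\int_0^t\big[(f,U_N)_{\Omega_N}+(g,\gamma U_N)_\T\big]ds .
\end{equation}
In particular, $\sup_tE_N+\int_0^TA_N\,dt\le C$ with $C$ independent of $N$.
\end{lemma}
\begin{proof}
For $W$ independent of $t$,
\[
\frac d{dt}m_{h_N}^N(U_N,W)=m_{h_N}^N(\partial_tU_N,W)+\int_\T\gamma U_N\,(U_N\cdot W)|_{z=h_N}dx .
\]
The form $m_h^N$ is positive definite on $X_N$. Thus, as long as $\max h_N<H$, \eqref{galerkin} is a Carath\'eodory system for $(\int_0^tU_N\,ds,\,U_N)\in X_N\times X_N$, and it has a local solution. The choice $W=U_N(t)$ gives
\[
E_N'+A_N=(f,U_N)_{\Omega_N}+(g,\gamma U_N)_\T .
\]
The initial condition and the Cauchy--Schwarz inequality give $E_N(0)\le E_0$. This proves \eqref{energyN} and $\sqrt{2E_N}\le M_0$. Since $\int_\T h_N=\int_\T h_0$, the choice of $H$ implies $|h_N|\le H-1$. Also $\|U_N\|_D^2\le NM_0^2$, so the solution extends to $[0,T]$.
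\end{proof}

The sequence $h_N$ is bounded in the space \eqref{regh}. By \eqref{pen}, $U_N'$ is bounded in $L^2(0,T;H_0^1(D_\omega)^2)$. We pass to a subsequence such that
\begin{equation}\label{conv}
h_N\to h\ \text{ in }C([0,T];W^{1,4}(\T)),\qquad U_N'\rightharpoonup u'\ \text{ in }L^2(0,T;H_0^1(D_\omega)^2),
\end{equation}
and set $u=\cL u'$.

\begin{lemma}\label{L:adm}
The pair $(u,h)$ is admissible, and $1_{\Omega_N}\nabla U_N\rightharpoonup1_{\Omega(t)}\nabla u$ in $L^2((0,T)\times D)$.
\end{lemma}
\begin{proof}
By \eqref{lift}, $U_N\rightharpoonup u$ and $\partial_th_N=\gamma U_N\rightharpoonup\gamma u$ in $L^2$. Thus $\partial_th=\gamma u$. The convergence of $h_N$ is uniform, so \eqref{pen} shows that $u'=0$ a.e.\ on $\{z>h\}$.

On the open set $\{(t,x):h<0\}$ the field $u'$ vanishes for all $z\in(0,H)$. Hence $\partial_th=-\Div'\int_0^Hu'dz=0$ there. For each $x$, the continuous function $h(\cdot,x)$ is therefore locally constant wherever it is negative. Since $h_0\ge0$, we conclude that $h\ge0$.

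The sequence $1_{\Omega_N}\nabla U_N$ is bounded in $L^2$. Its weak limit points equal $\nabla u$ on compact subsets of $\cQ$ and vanish on $\{z>h\}$, and the graph of $h$ is a null set. This gives the stated convergence and $u(t)\in V(h(t))$ for a.e.\ $t$. The remaining properties follow from Lemma~\ref{L:galerkin}, from $u=\partial_th\,e_3$ above the plate, and from $h_N(t)-h_0\in C_c^\infty(\omega)$.
\end{proof}

Let $J_k=\{t\in[0,T]:\supp\varphi^k\subset\Omega(t)\}$. This set is open in $[0,T]$. If $J\subset J_k$ is compact, then
\begin{equation}\label{inside}
\supp\varphi^k\subset\Omega_{h_N(t)}\quad\text{for all }t\in J\text{ and all sufficiently large }N .
\end{equation}
For such $t$ and $N$ the penalty terms in $a_{h_N}^N(U_N,W^k)$ vanish, and $W^k|_{z=h_N}=(\gamma W^k)e_3$.

\begin{lemma}\label{L:strong}
For a subsequence, $U_N\to u$ in $L^2((0,T)\times D)$ and $\partial_th_N\to\partial_th$ in $L^2((0,T)\times\T)$.
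\end{lemma}
\begin{proof}
\textbf{Convergence of momenta.}
Let $J\subset J_k$ be a compact interval. We have $\|U_N|_{z=h_N}\|_\T\le C\|\partial_zU_N\|_D\le CA_N^{1/2}$. Hence \eqref{galerkin}, \eqref{inside} and the bound on $E_N$ give, for large $N$,
\[
\Big|\frac d{dt}m_{h_N}^N(U_N,W^k)\Big|\le C_k\big(1+A_N^{1/2}+\|f\|_D+\|g\|_\T\big)\quad\text{a.e.\ on }J .
\]
So $m_{h_N}^N(U_N,W^k)$ is bounded in $H^1(J)$. Moreover $N^{-1}|(U_N,W^k)_D|\le C_kN^{-1/2}$. By the Arzel\`a--Ascoli theorem and a diagonal argument, we find a subsequence for which
\begin{equation}\label{mom}
\lim_{N\to\infty}m_{h_N(t)}(U_N(t),W^k)\quad\text{exists for every }k\text{ and every }t\in J_k .
\end{equation}

\textbf{Convergence at times of bounded dissipation.}
For $K>0$ put
\[
d_{N,M}(t)=\|U_N-U_M\|_D^2+\|\gamma U_N-\gamma U_M\|_\T^2,\qquad
G_{N,M}^K=\{t:A_N(t)\le K,\ A_M(t)\le K\}.
\]
We claim that, for every $t$ and $K$,
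\begin{equation}\label{pointwise}
d_{N,M}(t)\,1_{G_{N,M}^K}(t)\to0\quad\text{as }N,M\to\infty .
\end{equation}
Otherwise there are $N_j,M_j\to\infty$ with $t\in G_{N_j,M_j}^K$ and $\inf_jd_{N_j,M_j}(t)>0$. By Lemma~\ref{L:compact} we may assume that $U_{N_j}(t)$ and $U_{M_j}(t)$ converge in $L^2$, together with their traces $\gamma$, to elements $\bar U\ne\tilde U$ of $V(h(t))$. By \eqref{mom}, $m_{h(t)}(\bar U-\tilde U,W^k)=0$ whenever $\supp\varphi^k\subset\Omega(t)$. By the choice of the $\varphi^k$, the same holds with $\cL\varphi$ in place of $W^k$, for every $\varphi\in C_c^\infty(\Omega(t)\cap D_\omega)^2$. Lemma~\ref{L:dense}(i) now gives $\bar U=\tilde U$, a contradiction.

\textbf{Integration in time.}
Since $U_N=(\gamma U_N)e_3$ at $z=H$, we have
\[
\|U_N\|_D^2\le\|U_N\|_{\Omega_N}^2+C\|\gamma U_N\|_\T^2+C\|\partial_zU_N\|_{S_N}^2\le C(1+A_N/N).
\]
Thus $d_{N,M}\le C(1+A_N/N+A_M/M)$. By \eqref{pointwise} and dominated convergence, the integral of $d_{N,M}$ over $G_{N,M}^K$ tends to zero. The complement of $G_{N,M}^K$ has measure at most $C/K$, so the integral over it is at most $C(1/K+1/N+1/M)$. As $K$ is arbitrary, $\int_0^Td_{N,M}\,dt\to0$.
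\end{proof}

\begin{lemma}\label{L:limit}
We have $\cR(\cL\varphi,\gamma\cL\varphi)=0$ for all $\varphi\in C_c^\infty(\cQ^\circ)^2$, and \eqref{energy} holds for a.e.\ $t$.
\end{lemma}
\begin{proof}
First let $W=\alpha(t)W^k$ with $\alpha\in C_c^\infty([0,T))$ and $\supp\alpha\subset J_k$. We multiply \eqref{galerkin} by $\alpha$ and integrate by parts in time. By \eqref{inside}, the penalty terms are absent for large $N$. By \eqref{pen},
\[
\int_0^T\|U_{N,3}|_{z=h_N}-\gamma U_N\|_\T^2\,dt\le C\int_0^T\|\partial_zU_N\|_{S_N}^2dt\le C/N .
\]
Together with Lemmas~\ref{L:adm} and~\ref{L:strong}, this shows that $\int_0^Tb_{h_N}(U_N,W)\,dt$ converges to
\[
\int_0^T\Big[\tfrac12\int_{\Omega(t)}u\cdot\nabla(u\cdot W)-\tfrac12\int_\T(\gamma u)^2\gamma W-((u\cdot\nabla)W,u)_{\Omega(t)}\Big]dt .
\]
The first two terms cancel by Lemma~\ref{L:dense}(iii). The term containing $\Pi'$ converges by \eqref{conv}, and the term with the factor $N^{-1}$ tends to zero. The other terms converge by \eqref{conv} and Lemmas~\ref{L:adm} and~\ref{L:strong}. Using Lemma~\ref{L:dense}(ii) for the viscous term, we obtain $\cR(W,\gamma W)=0$.

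By a partition of unity, a general $\varphi\in C_c^\infty(\cQ^\circ)^2$ is a finite sum of functions supported in product sets $J\times B\subset\cQ^\circ$. Each of these is a $C^3$ limit of finite sums of products $\alpha\varphi^k$ of the above kind. Convergence of $\varphi$ in $C^3$ implies convergence of $\cL\varphi$ in $\tn\cdot$, which proves the first claim.

Next, multiply \eqref{energyN} by a nonnegative $\alpha\in C([0,T])$, drop the penalty terms and the term with the factor $N^{-1}$, and integrate over $(0,T)$. The right-hand side, the kinetic energy and $\Pi(h_N)$ converge. The terms $\|\Delta h_N\|_\T^2$ and $\|\nabla U_N\|_{\Omega_N}^2$ are weakly lower semicontinuous. Since $\alpha$ is arbitrary, Lemma~\ref{L:dense}(ii) gives \eqref{energy}.
\end{proof}

Lemmas~\ref{L:adm}, \ref{L:limit} and \ref{L:test} together prove the main result.

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass}, problem \eqref{model} has a weak solution on $(0,T)$ in the sense of Definition~\ref{def}. Here $T<\infty$ is arbitrary, and no condition is imposed on the size of the data or on the initial contact set.
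\end{theorem}

\begin{remark}
Suppose that the initial velocities are compatible, that is, $(u_0,h_1)$ lies in the closure of $\{(U,\gamma U):U\in V(h_0)\}$ in $L^2(\Omega_{h_0})^3\times L^2(\T)$. Let $t\downarrow0$ outside a suitable null set. For $W=\cL\varphi$ with $\varphi\in C_c^\infty(\Omega_{h_0}\cap D_\omega)^2$, the weak formulation gives $m_{h(t)}(u(t),W)\to(u_0,W)_{\Omega_{h_0}}+(h_1,\gamma W)_\T$. By \eqref{energy} and the weak lower semicontinuity of $\cE$, we have $\limsup m_{h(t)}(u,u)\le\|u_0\|_{\Omega_{h_0}}^2+\|h_1\|_\T^2$. Lemma~\ref{L:dense}(i) then shows that $(1_{\Omega(t)}u(t),\partial_th(t))\to(1_{\Omega_{h_0}}u_0,h_1)$ strongly in $L^2$.
\end{remark}

\subsection{The contact set}
The last result describes the transitions that a weak solution can undergo. The logarithmic functional in its proof is of the type used for thin film equations \cite{BF}; see also \cite{GH}.

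\begin{theorem}\label{thm:contact}
Every admissible pair, and thus every weak solution, has the following properties.
\begin{itemize}
\item[\rm(i)] For every $t\in[0,T]$ the sets $Z(t)$ and $Z(0)$ differ by a set of zero area.
\item[\rm(ii)] If $\log h_0\in L^1(\T)$, then $\sup_{0\le t\le T}\|\log h(t)\|_{L^1(\T)}<\infty$.
\item[\rm(iii)] Let $O$ be a connected component of $\{(t,x)\in[t_1,t_2]\times\T:h>0\}$, with time slices $O(t)$. Then the volume $\int_{O(t)}h(t,x)\,dx$ is constant on $[t_1,t_2]$.
\end{itemize}
\end{theorem}
\begin{proof}
The flux $q=\int_0^Hu'\,dz$ belongs to $L^2(0,T;H^1(\T)^2)$, and $\partial_th+\Div q=0$. Since $u'$ vanishes at $z=0$ and for $z\ge h$,
\begin{equation}\label{flux}
|q|\le h^{3/2}B,\qquad B:=\Big(\int_0^h|\partial_zu'|^2dz\Big)^{1/2}\in L^2((0,T)\times\T).
\end{equation}
For $\psi\in C^1(\T)$ and $0<\eps<\frac12$, \eqref{flux} and Lemma~\ref{L:LV} give
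\begin{align*}
\Big|\frac d{dt}\int_\T\psi\log(h+\eps)\,dx\Big|
&=\Big|\int_\T\frac{q\cdot\nabla\psi}{h+\eps}-\psi\,\frac{q\cdot\nabla h}{(h+\eps)^2}\,dx\Big|\\
&\le C_\psi\int_\T B\Big(1+\frac{|\nabla h|}{(h+\eps)^{1/2}}\Big)dx\le C_\psi\|B\|_\T .
\end{align*}
Hence $\int_\T\psi\,[\log(h(t)+\eps)-\log(h_0+\eps)]\,dx$ is bounded uniformly in $t$ and $\eps$. For $\psi=1$, monotone convergence and $h\le H-1$ give (ii). For general $\psi$ we divide by $\log\eps$. The quotient $\log(h(t)+\eps)/\log\eps$ is bounded and tends to $1_{Z(t)}$ as $\eps\to0$. Thus $\int_{Z(t)}\psi=\int_{Z(0)}\psi$ for all $\psi$, which proves (i).

For (iii) let $\beta_\eps(s)=\int_0^s\chi(r/\eps)\,dr$. The set $O$ is relatively open and $O\cap\{h\ge\eps\}$ is compact. So, near every point, $1_O\beta_\eps(h)$ coincides either with $\beta_\eps(h)$ or with $0$, and the analogous statement holds for $1_O\chi(h/\eps)$. By \eqref{flux},
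\[
\Big|\frac d{dt}\int_{O(t)}\beta_\eps(h)\,dx\Big|
=\frac1\eps\Big|\int_{O(t)}\chi'(h/\eps)\,\nabla h\cdot q\,dx\Big|
\le C\eps^{1/2}\|\nabla h\|_\T\|B\|_\T .
\]
We integrate in time and let $\eps\to0$.
\end{proof}

In particular, if $h_0>0$, then $Z(t)$ is a closed set of zero area at every time. The set $\omega\setminus Z(t)$, on which the plate equation in \eqref{model} is posed, is then open and of full measure in $\omega$.

\end{document}
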